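# Polynomial-Time Approximation Scheme for Routing to Heterogeneous Servers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jobs arrive in a Poisson stream at $n$ exponential servers of different speeds. A controller that sees the state of the system must route them so as to minimize the mean response time. In the *dispatching problem*, each job joins the queue of one server when it arrives. In the *slow-server problem*, jobs may wait in a central queue.

These are two basic models of load balancing among unequal machines. Both have been studied for over forty years, and in both the state space grows exponentially with $n$.

We give a polynomial-time approximation scheme for each problem, with the number of servers, their speeds and the load all arbitrary. The earlier optimality results that we know of require identical servers, at most three servers, or a limiting regime.

## 1 Background and Result

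An instance consists of rational speeds $\mu_1\ge\dots\ge\mu_n>0$ whose sum exceeds 1. Jobs arrive as a Poisson process of rate 1. Server $i$ has an independent Poisson clock of rate $\mu_i$. When it *ticks*, the job in service there departs. A tick at an idle server is *wasted*.

In the dispatching problem, each arrival is sent at once and for good to some server's queue. In the slow-server problem, arrivals join a central queue, from which they may be moved to idle servers. Service is never preempted. A *policy* acts after arrivals and ticks, and may use the whole past and random coins. Let $N(t)$ be the number of jobs present at time $t$, with $N(0)=0$. The cost of a policy is
$$\mathrm{COST}=\limsup_{T\to\infty}\frac1T\int_0^T\mathbb E N(t)\,dt,$$
which is the mean response time by Little's law. OPT is the infimum of the cost over all policies.

For dispatching, joining the shortest queue is optimal when the servers are identical [Win77, Web78]. For two unequal servers, an optimal policy is given by a switching curve [Haj84]. Asymptotically optimal rules are known in heavy traffic with a fixed set of servers [FS78, ES12], and in the many-server limit with fixed speeds and load [BM22]. Index heuristics have been proposed for the general case [ADGZ09].

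For the slow-server problem, Lin and Kumar proved that a threshold policy is optimal for two servers [LK84]. Proposed extensions to more servers turned out to be incomplete [dVZ06], and the case of one fast and two identical slow servers was settled only recently [WAC+26]. Light traffic [RM90] and the Halfin–Whitt limit [Arm05] are also understood.

To our knowledge it has remained open, for both problems, whether a near-optimal policy for a general instance can be computed efficiently. We show that it can (Theorem 1). For each fixed $\varepsilon>0$, a deterministic polynomial-time algorithm outputs a randomized policy of cost at most $(1+\varepsilon)\mathrm{OPT}$, and the policy takes polynomial time per event. The exponent of the running time is a tower in $1/\varepsilon$, so the result is a theoretical one. We make no claim about the structure of exactly optimal policies.

## 2 Summary of Approach

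Our partition of the servers follows the approximation scheme of Kenyon, Schabanel and Young for data broadcast [KSY00]. Their schedule decides only which *group* of messages to serve, and leaves the choice within the group to a fixed round-robin order. For a large group this makes a relaxation nearly tight. A pigeonhole argument then splits any instance into important items, groups of interchangeable items, and negligible items. We carry this split over to servers, and our fixed order of filling them resembles that round robin.

**A fixed order within a large group.** We would like to treat the fast servers as a single server fed by a single queue. With a central queue this is easy. In dispatching, a server that runs dry must wait for an arrival, and the capacity lost this way can change the cost by a constant factor. We show that a fixed order of filling the servers loses capacity at an explicit rate $w(Q)$, where $Q$ is the number of waiting jobs. We also show that no policy loses noticeably less. For equal speeds, $w$ is essentially the idleness term found by Gupta and Walton [GW19].

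**Extending to the general case.** We compute a scale $L$ for the number of jobs. If $L$ is bounded, a truncated system has polynomially many states. Otherwise, apart from two easy cases, the servers split into three classes:

- $A$: the *important* servers, which are almost always busy and form the pool.
- $B$: servers of speed about $1/L^2$, in a constant number of *groups*.
- $C$: slower servers, whose throughput is *negligible*.

The speed $1/L^2$ is critical because the queue needs time about $L^2$ to move by $L$. The algorithm then has three steps:

1. Replace $A$ by one queue, round the speeds of $B$, and drop $C$.
2. Truncate the queue and solve the resulting finite problem exactly.
3. Run the solution on the real servers, using the fixed order within $A$.

The main difficulty is that small losses of capacity accumulate forever. We show that every policy wastes enough capacity for an imitator to recover them. The analytic tools are standard: quadratic drift bounds [Kin62, ES12] and perturbed test functions [Kus84].

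## 3 Pooling a large group

Put $\mu_i=0$ for $i>n$, and $S(j)=\mu_1+\dots+\mu_j$. The function $S$ is concave. Let $m$ be the least integer with $S(m)\ge1$, and let $L\ge m$ be the least integer with $S(L)\ge1+1/L$. Server $i$ is *safe* if $i\le L$ and $\mu_i\ge1/(2L^2)$. The safe servers have total speed at least $1+1/(2L)$.

For a policy of finite cost, $\operatorname{Avg}f$ is the limit of $\frac1T\int_0^T\mathbb Ef\,dt$. The limit is taken along a sequence $T\to\infty$ on which $\mathbb EN(T)$ stays bounded and all the averages we use converge. In particular, the average departure rate is 1. We write $\mathcal Df$ for the drift of $f$, that is, its expected rate of change given the past.

Our policies may pretend that *dummy* jobs are present. Leaving these out can only lower the cost.

**Lemma 1 (Lower Bound).** *In both problems, $\mathrm{OPT}\ge1/(S(n)-1)$ and $\mathrm{OPT}\ge m-1$. If $L\ge2$, then $\mathrm{OPT}\ge L/11$.*

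*Proof.* The departure rate is at most $S(N)\le S(n)$, so comparison with an M/M/1 queue gives the first bound. Jensen's inequality gives $S(\operatorname{Avg}N)\ge1$, with $S$ interpolated linearly, and hence the second.

For the third, $N$ dominates the birth–death chain on $\{0,\dots,L-1\}$ with birth rate 1 and death rate $1+1/(L-1)$. Its stationary probabilities are within a factor $e$ of one another, so its mean is at least $(L-1)/(2e)$. ∎

**Notation.** We take $1/\varepsilon$ to be a sufficiently large integer. Let $K_0=\varepsilon^{-5}$ and $K_{j+1}=2^{K_j^8}$. In this section and the next, $K=K_j$ for some $j\le2/\varepsilon$, and
$$K'=K_{j+1},\qquad k=\lceil\varepsilon L\rceil,\qquad\theta=K/L^2,\qquad\tau=L^{1.9}.$$
We assume that $L$ exceeds a large computable constant $L_0(\varepsilon)$. Positive powers of $L$ are rounded to integers. Constants in $O(\cdot)$ are absolute, those in $O_\varepsilon(\cdot)$ depend only on $\varepsilon$, and $o(\cdot)$ refers to $L\to\infty$ with $\varepsilon$ fixed, uniformly over instances.

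The *pool* is a set $A=\{1,\dots,a\}$ with
$$a\le2L,\qquad|S(a)-1|\le K/L.\tag{1}$$
Thus $\mu_i\le2/i$ for $i\in A$. Put $d_j=\mu_j-\mu_{j+1}$ for $j<a$, and $d_a=\mu_a$. Let $I_j$ be the number of idle servers among $1,\dots,j$. The pool then wastes ticks at rate $W=\sum_{j\le a}d_jI_j$.

For the slow-server problem let $w\equiv0$. For dispatching let
$$u_j(q)=\bigl(S(j)-S(q+k)\bigr)^+,\qquad w(q)=\sum_{j\le a}d_j\frac{u_j(q)}{1-u_j(q)}.$$
Only indices $j>k$ contribute, and for these $u_j\le(1-k/a)S(a)\le1-\varepsilon/3$. The function $w$ is convex and nonincreasing, and it vanishes for $q\ge a$. Hence
$$w(q)\le\frac6{\varepsilon^2L},\qquad w(q+k)\le(1-\varepsilon/2)\,w(q).\tag{2}$$

**Definition 1 (Pooled system).** All arrivals join one queue, of length $Q$.

- Each tick of a pool server is *skipped* with probability $\bigl(w(Q)+1/(K'L)\bigr)/S(a)$. Otherwise it removes a job from the queue, if there is one.
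- Independently with probability $1/\tau$, an arrival is immediately preceded by a *review*. Only at reviews may jobs be moved from the queue to idle servers outside $A$.
- Dummies may be added to the queue after any event.

The cost counts $Q$ plus the number of busy outside servers.

**Lemma 2 (Pooling).** *Let $\sigma$ be a policy for the pooled system that uses only outside servers of speed at most $\theta$, and moves at most $K'L$ jobs per review. Then $\sigma$ yields a policy for the real system of cost at most $a+5k+\mathrm{COST}(\sigma)$.*

For the slow-server problem this is immediate. Keep all pool servers busy and copy the moves of $\sigma$. When a pool tick removes a job from the queue of $\sigma$, start that job on the server that ticked. After any other pool tick, start a dummy there.

For dispatching we need the fixed order. Let
$$D=L^{0.1},\qquad r=1/D,\qquad n_1=L^{0.8},\qquad\Lambda=L^{1.01}.$$
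A pool server is *quick* if $\mu_i\ge1/\Lambda$. The other pool servers have total speed at most $2L/\Lambda=o(1)$. Form an infinite list of *slots*, each owned by a pool server, in four parts:

1. One slot for each of the servers $1,\dots,a$, in this order.
2. $D$ slots for each pool server $i\le n_1$. These number fewer than $k$ in all.
3. One slot for each quick server, in order of index.
4. A weighted round robin of the quick servers: the pairs $(i,h)$, $h=1,2,\dots$, sorted by the key $h/\mu_i$.

A server holding $z$ jobs fills its first $z$ slots. To *place* a job is to send it to the owner of the first vacant slot. The list has the following property:

(★) Among any $2L$ consecutive slots after part 2, server $i$ owns at most $3\mu_i\Lambda$.

Indeed, suppose that $i$ owns $h+1$ of these slots in part 4. Each quick server $i'$ owns at least $\mu_{i'}h/\mu_i-1$ slots between the first and the last of them. Summing over $i'$ gives $h/(2\mu_i)-2L\le2L$. Including part 3, server $i$ therefore owns at most $8\mu_iL+2\le3\mu_i\Lambda$.

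> **Algorithm 1: Dispatching within the pool**
>
> Simulate $\sigma$ on the real arrivals and ticks. Let $F$ be the number of jobs in the pool, including dummies, and let $p$ be the number of open *requests*.
>
> 1. At a review, cancel all open requests. Then open one for each server that $\sigma$ fills. A request is also cancelled when its server ticks.
> 2. Mark each arrival with probability $r$. If it is marked and some request is open, send it to that server and close the request. Otherwise place it.
> 3. At time 0 and after every event: (a) if a slot beyond position $F+k$ is filled, place a dummy; (b) then place dummies until $F\ge a+4k+Q+p$.

*Proof of Lemma 2 for dispatching.* Rule 3(a) keeps all filled slots within the first $F+k$ positions. Let $\Delta=F-(a+4k+Q+p)\ge0$. A server with an open request is busy under $\sigma$ but really idle. So the real system has at most $a+4k+\Delta$ more jobs than the pooled one, and it suffices to bound the average of $\Delta$ by $k$.

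Call wasted pool ticks, cancellations and dummies of rule 3(a) *losses*. Call skipped ticks *credits*. An event changes $\Delta$ by at most its losses minus its credits, after which rule 3(b) restores $\Delta\ge0$. We may therefore use the reflection lemma (Lemma 7).

Cut time into windows of length $L^{1.2}$. Fix a window, and condition on the history at the start of the *previous* window. "Almost certainly" will mean with failure probability smaller than every inverse power of $L$.

*Step 1: almost certainly, rule 3(a) is not used in the window.* Let $t_0=L^{1.05}$. By Chernoff bounds, the following hold almost certainly throughout the two windows.

- In every interval of length at most $t_0$, pool ticks outnumber unmarked arrivals by at most $k/2$, since the mean excess is $O(L^{0.95})$. So $F$ falls by at most $k/2$ in such an interval.
- In every interval of length $t_0$, each quick server $i$ ticks more than $3\mu_i\Lambda$ times.

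Suppose that at time $t$ server $i$ fills position $x>F(t)+k$. During $[t-t_0,t]$ we had $F\le F(t)+k/2$, so no position at or beyond $x$ was newly filled. Thus $x$ was filled throughout, and $i$ received no job. Each tick of $i$ in this interval emptied a different slot in positions $x+1,\dots,x+k$. This contradicts (★).

*Step 2: almost certainly, few early slots are vacant.* For $P\le5L$, let $v_P$ count the vacant slots among the first $P$.

Suppose that $F\ge P+k$. Then $v_P\le k$. The last $k$ filled slots lie in $(F-k,F+k]$, so by (★) their owners have total speed at least $k/(3\Lambda)$. Ticks of these servers do not change $v_P$. Hence $v_P$ rises at rate at most $S(a)-k/(3\Lambda)$. If it is positive, it falls at each unmarked arrival, and these come at rate $1-r$.

Let $v_P^*$ be a birth–death chain with exactly these two rates, started from $k$ at the beginning of the previous window. Couple it with $v_P$ so that the inequality $v_P\le v_P^*$ is preserved while $F\ge P+k$. The death rate exceeds the birth rate by at least $\varepsilon L^{-0.01}/4$. So almost certainly $v_P^*<D$ throughout the current window, for all $P\le5L$.

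We claim that $v_P\le v_P^*$ whenever $F\ge P+2k$. This is clear if $F\ge P+k$ has held since the chain was started. Otherwise, consider the last moment at which $F<P+k$. No position at or beyond $P+2k$ was filled then. One has been filled since, and at that moment $v_P=0$. The claim follows.

Take $P=\min(5L,a+2k+Q)$. The first $P$ slots include parts 1 and 2, and the part 3 slot of every quick server $i\le Q+k$. So almost certainly the state is *good* throughout the window, meaning that:

- every pool server $i\le n_1$ has at least two jobs;
- fewer than $D$ pool servers are idle;
- fewer than $D$ quick servers $i\le Q+k$ have exactly one job.

*Step 3: wasted ticks.* In a good state, $I_j$ is zero and cannot rise for $j\le n_1$. For $j>n_1$ it rises at rate at most $u_j(Q)+e_j$. Here $e_j=2D/n_1$ if $j$ is quick, and $e_j=2D/n_1+2L/\Lambda$ otherwise. If $I_j$ is positive, it falls at rate at least $1-r$. Note that
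$$\sum_{j>n_1}d_je_j\le4D/n_1^2+2L/\Lambda^2=o(1/L).$$
Consider the function
$$\Phi=\sum_{j>n_1}d_j\frac{I_j(I_j+1)}{2(1-u_j(Q))}.$$
The moves of the $I_j$ contribute to $\mathcal D\Phi$ at most
$$\sum_{j>n_1}d_j\frac{(u_j+e_j)(I_j+1)-(1-r)I_j}{1-u_j}\le w(Q)-(1-o(1))W+o(1/L).$$

Raising $Q$ does not raise $\Phi$. Lowering $Q$ by one raises $u_j$ by at most $2/k$, and only for $j>k$, so it raises $\Phi$ by $O_\varepsilon(D^2/L^2)=o(1/L)$. Such unit decreases occur at rate at most $2+K'L/\tau\le3$.

In a good state $0\le\Phi\le1$. Integrate the drift from the start of the window until the state is first not good or the window ends. Since $w=O_\varepsilon(1/L)$, the expected number of wasted pool ticks in this period is at most $\mathbb E\int w(Q)\,dt+o(L^{0.2})$. In a good state $W\le2D/n_1$, so the second moment of this number is $O(L)$.

*Step 4: cancellations.* Almost certainly the previous window contains $K'L$ marked arrivals. Then every request open in the current window comes from a review in one of the two windows. The number $\rho$ of these reviews is Poisson with mean $O(L^{-0.7})$.

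Reviews cancel at most $K'L(\rho-1)^+$ of these requests. This quantity has mean $o(1)$ and second moment $o(L)$. Ticks cancel them at rate at most $K'L\theta=O_\varepsilon(1/L)$, and only after one of the $\rho$ reviews. The same two moment bounds therefore hold for these cancellations.

*Conclusion.* The number of losses in a window has moments polynomial in $L$. By Cauchy–Schwarz, the exceptional events thus add only $o(1)$ to the estimates above. Credits occur at rate $w(Q)+1/(K'L)$. So losses minus credits have conditional mean at most $-L^{0.2}/(2K')$, and losses plus credits have second moment $O(L)$. Lemma 7 bounds the average of $\Delta$ by $O_\varepsilon(L^{0.8})\le k$. ∎

## 4 Routing to $A$ and $B$

We now treat the critical case. In addition to (1), assume that
$$\mu_i\le\theta\ \text{ for all }i>a,\qquad\text{and at most $k$ pool servers have speed at most }K'/L^2.\tag{3}$$

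Let $B$ be the set of outside servers of speed at least $1/(K'L^2)$, and let $C$ be the set of the remaining outside servers. Every safe server lies in $A\cup B$. Round each speed in $B$ down to a number $\hat\mu_i$ of the form $(1+1/K')^h/(K'L^2)$ with $h$ an integer. Divide $B$ into *groups* by rounded speed, keeping safe and unsafe servers apart. There are $O_\varepsilon(1)$ groups.

**Definition 2 (Finite system).** Let $b=\beta L$, where $\beta\in\{2^jK^5:0\le j<K^6\}$. The system $\mathcal F_b$ is the pooled system with outside servers $B$, running at their rounded speeds, and with one added rule. When $Q$ reaches $b$, a *flush* occurs: the controller pays $5Lb^2$, the queue is reset to $20L$, and all safe servers of $B$ become busy.

A state of $\mathcal F_b$ consists of $Q$ and the number of busy servers in each group. Let $\operatorname{val}(\mathcal F_b)$ be its optimal average cost, including payments. We couple it with the real clocks by *accepting* each tick of $i\in B$ with probability $\hat\mu_i/\mu_i$.

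**Lemma 3 (Flushing).** *An optimal policy for $\mathcal F_b$ yields a policy $\sigma$ as in Lemma 2 with $\mathrm{COST}(\sigma)\le\operatorname{val}(\mathcal F_b)$.*

*Proof.* Simulate $\mathcal F_b$ and copy its moves. The two queues agree, and every server that is busy under $\sigma$ is busy in the simulation. At a flush, pause the simulation. Until $Q\le20L$, fill all idle safe servers of $B$ at each review. Then pad the queue to $20L$ and resume. At most $b\le K'L$ jobs are moved per review.

During a pause $w(Q)=0$. Let $M$ and $M'$ count the busy and the idle safe servers of $B$, and put $\Phi=Q+M+\theta\tau M'$. Note that $\theta\tau=o(1)$. Reviews contribute $-\theta M'$ to $\mathcal D\Phi$, which makes up for the capacity of the idle servers. Therefore
$$\mathcal D\Phi\le-\frac1{2L}+\frac1{K'L}+\theta^2\tau L\le-\frac1{4L}.$$
The squared jumps of $\Phi$ accrue at rate at most $3+\theta L+(\theta\tau L)^2/\tau\le4$. Since $\Phi\ge20L$, we get $\mathcal D(\Phi^2)\le-\Phi/(4L)$. So the expected integral of $Q+M$ over the pause is at most $4L(b+L)^2\le5Lb^2$.

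A job moved to an unsafe server stays there for expected time $1/\mu_i$, pauses included, while $\mathcal F_b$ pays $1/\hat\mu_i$ for it. Finally, simulated time never runs ahead of real time. Hence the expected cost of $\sigma$ up to time $T$ is at most that of $\mathcal F_b$ up to time $T$, plus a constant. ∎

**Proposition 1.** *Under (1) and (3), $\;a+\min_b\operatorname{val}(\mathcal F_b)\le(1+O(\varepsilon))\,\mathrm{OPT}$.*

*Proof.* Fix a policy of finite cost for the real system, called the *reference*. Let $g=\operatorname{Avg}N$, so that $L=O(g)$ by the proof of Lemma 1. Put $\nu=K'^{-1/3}$. The quantities $N$, $W$ and $I=I_a$ refer to the reference, and $R$ is its number of waiting jobs. We construct a policy for $\mathcal F_b$ of cost at most $g-a+O(\varepsilon g)$. The value of $b$ is chosen in Step 6.

*Step 1: the reference keeps the pool busy.* The outside servers have throughput at most $\theta g$. So $\operatorname{Avg}W\le S(a)-1+\theta g=O(Kg/L^2)$. By (3), $W\ge(I-k)K'/L^2$. Therefore
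$$\operatorname{Avg}I=O(\varepsilon g),\qquad\operatorname{Avg}\mathbf 1_{I\ge2k}=O\!\left(\frac{Kg}{\varepsilon K'L}\right).\tag{4}$$

*Step 2: the imitation.* Run the reference and $\mathcal F_b$ on the same arrivals and ticks. Each server that is busy in $\mathcal F_b$ carries one of three labels.

- A *matched* server is also busy in the reference.
- An *extra* server is safe, and idle in the reference. It becomes matched if the reference starts a job there.
- A *stale* server was filled by a flush, or was matched and then had a tick that was not accepted. It stays stale until it becomes idle.

Let $E$ and $G$ count the extra and the stale servers. We keep $E\le k$. Let $U$ count the servers of $B$ that are busy in the reference but not matched. Define
$$X=(R-I+2k)^+,\qquad Y=Q+E-X-U.$$
Thus $Y$ measures how far $\mathcal F_b$ has fallen behind. Let $H\in[0,1]$ be the function of Lemma 8, with $H=0$ for the slow-server problem. Put
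$$\tilde Y=Y-(1-\varepsilon/2)H,\qquad y=(\tilde Y-2k)^+\le b.$$
If $y>0$, then $Q\ge X+U+k$.

The policy does nothing at a review with $y=0$. At a review with $y>0$, it first fills every idle server of $B$ that is busy in the reference, and labels it matched. It then fills idle safe servers of $B$, labelling them extra, until $E=k$ or none is left. The queue is long enough for this.

*Step 3: two drifts.* Split each event into four stages:

1. the review, if there is one;
2. the arrival or tick itself, together with the whole change in $H$;
3. the starts of service in the reference;
4. the flush, if there is one.

An arrival counts as waiting until stage 3. In this step and the next, $\mathcal D$ refers to stage 2.

Let $V$ and $W'$ be the number and the total speed of the safe servers of $B$ that are idle in the reference. Put
$$\tilde W=\mathcal DX+S(a)-1,\qquad\omega=\tilde W^++W'.$$
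If $X\ge1$, then $\tilde W=W$. If $X=0$, then $\mathcal DX\ge0$, so $\tilde W\ge-K/L$.

Let $Z$ be $X$ plus the number of safe servers of $B$ that are busy in the reference. Since the safe servers have total speed at least $1+1/(2L)$,
$$\mathcal DZ\le\omega-\frac1{2L}.\tag{5}$$

Now suppose that $y>0$. Every extra server has rounded speed at least $1/(4L^2)$, so
$$\mathcal DY\le\frac1{K'L}+w(Q)-\tilde W+\theta U-\frac E{4L^2}.$$
Let $U'=\min(k,V)-E\ge0$. As $\min(k,V)\ge\varepsilon V$ and $W'\le\theta V$, we have $E/(4L^2)\ge W'/K^2-\theta U'$.

If $I<2k$, then $X>R$, so $\tilde W=W$ and $Q\ge R+k$. By (2) and Lemma 8,
$$w(Q)-(1-\varepsilon/2)\mathcal DH\le(1-\varepsilon/2)\bigl(w(R)-\mathcal DH\bigr)\le(1-\varepsilon/2)W+\nu/L.$$
If $I\ge2k$, we use only $w\le K/L$ and $|\mathcal DH|\le K\sqrt{K'}/L$. In both cases,
$$\mathcal D\tilde Y\le-\omega/K^2+\theta(U+U')+e,\tag{6}$$
where $e=O(\nu/L)+O(K\sqrt{K'}/L)\mathbf 1_{I\ge2k}$. By (4), $\operatorname{Avg}e=O(\nu g/L^2)$.

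*Step 4: a potential.* Inequality (5) says that the reference must waste capacity, and (6) says that the imitator recovers part of it. To combine them, put
$$b'=K^2b,\qquad\varphi(z)=b'+\frac{b'z}{b'+z},\qquad\Psi=y^2\varphi(Z).$$
The function $\varphi$ is concave, with $b'\le\varphi\le2b'$ and $0<\varphi'\le1$. Also $\varphi'\ge1/4$ on $[0,b']$.

Consider first stages 1, 3 and 4.

- Reviews and starts in $A$ leave $Y$ and $Z$ unchanged. Flushes lower $Y$ and leave $Z$ unchanged.
- A start in $B$ never raises $Y$. It raises $Z$ only if $X=0$, and then it lowers $Y$ by one. Since $\varphi\ge y$, it does not raise $\Psi$.
- A start in $C$ raises $\Psi$ by $O(bb')$. Such starts have average rate at most $g/(K'L^2)$.

In stage 2, jumps $\delta$ of $\tilde Y$ and $\delta'$ of $Z$ satisfy $|\delta|\le2$ and $|\delta'|\le1$. They change $\Psi$ by at most
$$y^2\varphi'(Z)\,\delta'+2y\varphi(Z)\,\delta+O(b')|\delta|.$$
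When $Q=0$, the potential is zero before and after the jump, so we count the last term only when $Q\ge1$.

For $Q\ge1$ and $I<2k$, the quantity $Y$ moves only at wasted or skipped pool ticks, and at ticks of servers counted by $U$ or $E$. These have average rate $O(Kg/L^2)$. For $I\ge2k$ there are further moves, at rate at most 3. By (4) and Lemma 8, the sum of the $|\delta|$ therefore grows at average rate $O(\nu g/L)$.

Now substitute (5) and (6). The terms in $\omega$ have nonpositive sum, because $y^2\varphi'\le yb\le2y\varphi/K^2$. Since $\Psi$ is bounded, its average rate of change is zero. Writing $\Gamma=\operatorname{Avg}[y^2\mathbf 1_{Z\le b'}]$, we obtain
$$\frac\Gamma{8L}\le O(K^2b^2)\left(\theta\operatorname{Avg}\bigl[(U+U')\mathbf 1_{y>0}\bigr]+\frac{\nu g}{L^2}\right).\tag{7}$$

*Step 5: the mismatch.* Let $f$ be the average rate of flushes. A matched server turns stale at rate $\mu_i-\hat\mu_i\le\hat\mu_i/K'$, and stays stale for mean time $1/\hat\mu_i$. A flush creates at most $L$ stale servers, each for mean time at most $4L^2$. Thus
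$$\operatorname{Avg}G\le g/K'+4L^3f.\tag{8}$$

The sum $U+U'$ rises only at the reference's starts and completions in $B$, and at completions of extra servers. It rises by at most one each time, so at average rate $O(\theta g)$. A review with $y>0$ leaves $U+U'\le G$. Reviews have rate $1/\tau$, so
$$\operatorname{Avg}\bigl[(U+U')\mathbf 1_{y>0}\bigr]\le\operatorname{Avg}G+O(\tau\theta g)=O(\nu g+L^3f).$$
Since $K^3\beta^2\nu\le K^{-2}$, inequality (7) becomes
$$\Gamma=O\bigl(Lg/K^2+K^3L\cdot Lb^2f\bigr).\tag{9}$$

*Step 6: the choice of $b$.* Reviews and flushes aside, $Q$ has drift at most $3K/L$ when it is positive. So $((Q-b/2)^+)^2$ has drift at most $(4Kb/L)\mathbf 1_{Q>b/2-1}$. Reviews do not raise this quantity, and each flush lowers it by $b^2/4$. Hence
$$Lb^2f\le16Kb\operatorname{Avg}\mathbf 1_{Q>b/2-1}.$$
We have $Q\le Y+X+U\le y+N+5k$. So $Q>b/2-1$ implies either that $N\ge b/8$, or that $y\ge b/4$ and $Z\le b'$.

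The $K^6$ candidate values of $b$ double successively, so $\sum_bb\,\mathbf 1_{N\ge b/8}\le16N$. By the pigeonhole principle, one of them satisfies $b\operatorname{Avg}\mathbf 1_{N\ge b/8}\le16g/K^6$. For this value,
$$Lb^2f=O(g/K^5+K\Gamma/b).$$
Substituting in (9) and using $b\ge K^5L$ gives $\Gamma=O(Lg/K^2)+O(\Gamma/K)$. As $\Gamma$ is finite and $K$ is large, we conclude that $\Gamma=O(Lg/K^2)$ and $Lb^2f=O(\varepsilon g)$.

*Step 7: the cost.* The payments are $O(\varepsilon g)$, and by (8) so is $\operatorname{Avg}G$. By Cauchy–Schwarz and Markov's inequality,
$$\operatorname{Avg}y\le\sqrt\Gamma+(b/b')\operatorname{Avg}Z=O(\varepsilon g).$$
The number of jobs in $\mathcal F_b$ equals $Y+X+G$ plus the number of servers of $B$ that are busy in the reference. This is at most $N-a+I+y+G+5k$. By (4), its average is at most $g-a+O(\varepsilon g)$. Lemma 6 then gives the same bound on $\operatorname{val}(\mathcal F_b)$. ∎

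## 5 The case of few jobs

When $L$ is bounded, no grouping is needed.

**Lemma 4 (Truncation).** *If $L\le L_0(\varepsilon)$, a policy of cost at most $(1+\varepsilon)\mathrm{OPT}$ can be computed in polynomial time, for either problem.*

*Proof.* To *clear* the safe servers, send each arrival to a random safe server, chosen with probability proportional to its speed, until all safe servers are empty. With a central queue, this is done by earmarking jobs for servers.

Let $z_i$ be the number of jobs of safe server $i$, and let $z=\sum z_i$. Put $c=1/(6L^3)$ and $\rho=1/(4L^2)$. The speed of each safe server is at least $2\rho$, and exceeds its arrival rate by at least $c$. So for $z\ge1$,
$$\mathcal D\sum z_i(z_i+1)\le2-2cz,\qquad\mathcal D(1-\rho^z)\le-\rho^z/2.$$
Thus $\sum z_i(z_i+1)+4\rho^{-2/c}(1-\rho^z)$ has drift at most $-cz$. Starting from $x\ge1$ jobs, the expected integral of $z$ during a clearing is therefore at most $c_Lx^2$, where $c_L=(2+4\rho^{-2/c})/c$.

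Let $\mathcal G_b$ be the original system with one added option. At an arrival, the controller may delete the new job, the central queue if there is one, and all jobs at safe servers. If these are $x$ jobs in all, it pays $c_Lx^2$. It must take this option if the arrival finds $b$ jobs. There are at most $(n+2)^b$ states, so Lemma 6 applies for constant $b$.

A real policy can follow an optimal policy for $\mathcal G_b$. At a deletion, it pauses the simulation, gives the unassigned jobs to server 1, and clears. Queues at unsafe servers are never longer than in the simulation, so no job's expected stay there is longer. As in Lemma 3, the cost is at most $\operatorname{val}(\mathcal G_b)$.

Conversely, take a reference policy with $\operatorname{Avg}N=g$, and let $b=2^j$ with $j\ge1$. In $\mathcal G_b$, copy the reference whenever a job is available for its move, with one exception. When an arrival finds $N=b$, begin an *emergency*, and delete at every arrival until $N\le b/2$. No queue of $\mathcal G_b$ is ever longer than that of the reference.

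The first deletion of an emergency costs at most $c_L(b+1)^2$, and each later one costs $c_L$. To reach a new emergency, $N$ must climb from $b/2$, which takes $b/2+1$ arrivals that find $N\ge b/2$. So the payments average at most $4c_Lb\operatorname{Avg}\mathbf 1_{N\ge b/2}$.

Since $\sum_{j\ge1}2^j\mathbf 1_{N\ge2^{j-1}}\le4N$, some $j\le\lceil16c_L/\varepsilon\rceil$ makes the payments at most $\varepsilon g$. We try all these $j$ and keep the best. ∎

## 6 PTAS for Routing

**Theorem 1 (PTAS).** *Fix a sufficiently small $\varepsilon>0$ with $1/\varepsilon$ an integer. Given any instance of the dispatching problem or of the slow-server problem, Algorithm 2 computes in polynomial time a policy with*
$$\mathrm{COST}\le(1+O(\varepsilon))\,\mathrm{OPT}.$$

The constant is absolute, so rescaling $\varepsilon$ gives the ratio $1+\varepsilon$. It remains to find the pool. As in [KSY00], we look for a band of scales that contains little.

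**Lemma 5 (Partition).** *Let $L>L_0(\varepsilon)$. In polynomial time one can find $K$ and $a$ satisfying (1) and one of the following:*

1. *$a=n\le k$;*
2. *$a\le m+k$ and $S(a)\ge1+8/(\varepsilon^2L)$;*
3. *$L\le n/\varepsilon$ and (3) holds.*

*Proof.* If $n\le k$, then $1<S(n)=S(L-1)<1+1/(L-1)$. Take $a=n$ and $K=K_0$. From now on let $n>k$, so that $L\le n/\varepsilon$. Note that $m+k\le2L$.

Suppose that $S(m+k)\ge1+8/(\varepsilon^2L)$. Let $a$ be the least index at which $S$ reaches this value. By the minimality of $L$ we have $a\ge L$, so $\mu_a\le S(L-1)/(L-1)\le2/L$. Hence (1) holds with $K=K_0$.

Otherwise $\mu_{m+k}\le(S(m+k)-S(m))/k\le K_0/L^2$. Let $a_j$ count the servers of speed greater than $K_j/L^2$. Then $2L\ge m+k>a_0\ge a_1\ge\cdots$. By the pigeonhole principle, $a_j-a_{j+1}\le k$ for some $j<2/\varepsilon$. Taking $a=a_j$ and $K=K_j$ gives (3). It also gives (1), since
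$$1-K/L\le S(m)-m\theta\le S(a)\le S(m+k)\le1+K/L.\qquad∎$$

> **Algorithm 2: The PTAS**
>
> 1. Compute $L$. If $L\le L_0(\varepsilon)$, output the policy of Lemma 4 and stop.
> 2. Find $K$ and $a$ by Lemma 5.
> 3. In cases 1 and 2, let $\sigma$ be the pooled policy that uses no outside server.
> 4. In case 3, solve every $\mathcal F_b$, keep one of least value, and obtain $\sigma$ from Lemma 3.
> 5. Output the policy that Lemma 2 builds from $\sigma$.

*Proof of Theorem 1.* By Lemma 4 we may assume that $L>L_0$. Then $k=O(\varepsilon)\mathrm{OPT}$ by Lemma 1. By Lemma 2 it suffices to show that $a+\mathrm{COST}(\sigma)\le(1+O(\varepsilon))\mathrm{OPT}$.

In case 1, $a\le k$ and $w\equiv0$, so the pooled system is an M/M/1 queue. Since $S(n)-1\ge1/L$, Lemma 1 gives
$$\mathrm{COST}(\sigma)=\frac1{S(n)-1-1/(K'L)}\le\frac{\mathrm{OPT}}{1-1/K'}.$$

In case 2, by (2) the queue is served at rate at least $1+1/(\varepsilon^2L)$. So $\mathrm{COST}(\sigma)\le\varepsilon^2L$, while $a\le\mathrm{OPT}+1+k$ by Lemma 1.

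In case 3, the bound follows from Lemma 3 and Proposition 1.

We turn to the running time. The number $L$ has polynomially many bits and is found by binary search. In case 3 we have $L\le n/\varepsilon$, so each $\mathcal F_b$ has $n^{O_\varepsilon(1)}$ states and actions, and Lemma 6 applies.

Algorithm 1 stores only a counter and a request flag for each server. The position of a slot is given by a sum of at most $n$ rounded quotients. So the first vacant slot and the last filled slot are found in time polynomial in the input size and the bit length of the counters. The initial counters are found by binary search. After time 0, rule 3(b) places at most one dummy per event, except at the end of a flush, when it places $O(L)=O(n/\varepsilon)$. ∎

## 7 Technical lemmas

The first lemma is standard [Put94, Chapters 9 and 11]. It applies to our finite systems because arrivals and ticks together form a Poisson process of constant rate $1+S(n)$.

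**Lemma 6 (Finite problems).** *Consider an explicitly given finite Markov decision problem with rational data. Linear programming finds, in polynomial time, a stationary policy of minimum long-run average cost. No randomized, history-dependent policy has a smaller lower limit of expected average cost.*

The next lemma is Kingman's argument [Kin62], with a lag of one window.

**Lemma 7 (Reflection).** *Given two counting processes, of losses and of credits, let $\Delta(t)$ be the maximum over $s\le t$ of the losses minus the credits in $(s,t]$. Cut time into equal windows $0,1,\dots$. In window $j$, let $\xi_j$ be the losses minus the credits, and let $\zeta_j$ be their sum. Suppose that $\mathbb E\zeta_0^2<\infty$ and that, for $j\ge1$,*
$$\mathbb E\zeta_j^2\le v,\qquad\mathbb E[\xi_j\mid\text{history at the start of window }j-1]\le-\alpha<0.$$
*Then the long-run average of $\mathbb E\Delta$ is at most $2v/\alpha+\sqrt v$.*

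*Proof.* Let $\Delta_j$ be the value at the start of window $j$. Then $\Delta_{j+1}\le\max(\Delta_j+\xi_j,\zeta_j)$ and $|\Delta_j-\Delta_{j-1}|\le\zeta_{j-1}$. So
$$\Delta_{j+1}^2\le\Delta_j^2+2\Delta_{j-1}\xi_j+2\zeta_{j-1}\zeta_j+2\zeta_j^2.$$
For $j\ge2$ this gives $2\alpha\,\mathbb E\Delta_{j-1}\le\mathbb E\Delta_j^2-\mathbb E\Delta_{j+1}^2+4v$. Sum over $j$, and use $\Delta\le\Delta_j+\zeta_j$ within window $j$. ∎

The last lemma is the converse of Lemma 2. It says that every dispatching policy wastes capacity at a rate of about $w(R)$ or more.

**Lemma 8 (Unavoidable waste).** *Assume (1) and (3) in the dispatching problem. Let $R$ be the number of waiting jobs, and let $\nu=K'^{-1/3}$. There is a function $H$ of the queue lengths, with values in $[0,1]$, such that under every policy and in every state*
$$W+\mathcal DH\ge w(R)-\nu/L.$$
*Moreover, the absolute values of the jumps of $H$ accrue at rate at most $K\sqrt{K'}/L$.*

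*Proof.* Let $J=\lceil\sqrt{K'}\rceil$. For $0\le u\le1-\varepsilon/3$, define
$$\gamma_i(u)=\frac{i+1-(J+1)u^{J-i}}{1-u}\qquad(0\le i\le J),$$
and put $\gamma_i=0$ for all other $i$. The numerator is concave in $i$, nonnegative at $i=0$, and zero at $i=J$. So $\gamma_i\ge0$. For all $i\ge0$,
$$i+u\gamma_i-\gamma_{i-1}\ge\frac{u-(J+1)u^{J+1}}{1-u}.\tag{10}$$
Indeed, equality holds at $i=0$. The left side equals $u/(1-u)$ for $1\le i\le J$, and it equals $i>3/\varepsilon$ for $i>J$.

Define
$$H=\sum_{k<j\le a}d_j\sum_{0\le i<I_j}\gamma_i\bigl(u_j(R)\bigr).$$
Since $\sum_{j>k}d_j\le2/k$, we have $0\le H=O_\varepsilon(1/L)\le1$.

At most $R$ servers hold two or more jobs. So if $I_j<J\le k$, all but at most $R+k$ of the servers $1,\dots,j$ hold exactly one job, and $I_j$ rises at rate at least $u_j(R)$. It falls at rate at most 1, since only an arrival can lower it. By (10), the sum of $W$ and the drift of $H$ due to the $I_j$ is at least
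$$w(R)-\frac2k\cdot\frac3\varepsilon(J+1)(1-\varepsilon/3)^J\ge w(R)-\frac\nu{2L}.$$

A unit change in $R$ moves each $u_j$ by at most $2/k$, and so moves $H$ by $O_\varepsilon(1/L^2)$. It has no effect unless $R\le a$, and in that case $R$ changes at rate at most $1+S(a)+a\theta\le4$. This proves the inequality.

Finally, events that change some $I_j$ occur at rate at most 3, and each moves $H$ by $O(J/(\varepsilon^2L))$. As $K\ge\varepsilon^{-5}$, the bound on the jumps follows. ∎
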